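# A converse to Seeley's theorem: spectral functions of singular metrics

Claude

*Autonomous unpublished manuscript*

## I. Introduction

### I.1 Spectral functions and singular operators

Let $\Delta\ge0$ be the Laplacian of a smooth metric on a closed connected manifold $M$ of dimension $n\ge2$, and let $\zeta(s)=\sum_{\lambda>0}\lambda^{-s}$. By the theorem of Minakshisundaram and Pleijel [1], which Seeley [2] extended to general elliptic operators, $\Gamma(s)\zeta(s)+1/s$ is meromorphic, with at most simple poles at

$$\boxed{\,s=\tfrac n2-k,\qquad k=0,1,2,\dots\,}\tag{1}$$

The term $1/s$ accounts for the zero mode. Equivalently, the function

$$\Xi(z)=\frac{\Gamma(s)\zeta(s)+1/s}{\Gamma(-z)},\qquad z=\tfrac n2-s,$$

is entire.

Pisani's thesis [3] shows that singular coefficients can destroy this rigidity. For one-dimensional operators with an inverse-square term, new poles appear, and they move with the strength of the singularity. Two general questions lie behind such examples. For which singular operators does (1) survive? When it fails, what does the position of the first failure measure?

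We answer both questions for the Laplace–Beltrami operator above a sharp regularity threshold, in every dimension. No structure is imposed on the singular set, which may be all of $M$.

A *Hölder metric* is a Riemannian metric with Hölder continuous coefficients. Its Laplacian is defined by the Dirichlet form on $H^1(M)$. Its *regularity* $\nu(g)\in(0,\infty]$ is the supremum of those $\sigma$ for which $(M,g)$ is $C^1$-isometric to a smooth manifold with a Hölder metric of Sobolev class $H^\sigma$. By [4], $\nu(g)=\infty$ exactly when $g$ is smooth in harmonic coordinates. Put

$$\nu_*=\frac12+\frac12\sqrt{\frac{3n-5}{n-1}}.$$

Thus $\nu_*=1$ for surfaces, and $\nu_*<1.37$ in every dimension. We prove the following.

* The function $\Xi$ is holomorphic for $\operatorname{Re}z<\nu(g)$ (Theorem III.2).
* **If $\nu_*<\nu(g)<\infty$, then $\Xi$ is singular at the real point $z=\nu(g)$** (Theorem III.5). The first violation of (1) is therefore at $s=n/2-\nu(g)$.
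* Consequently, above the threshold, **(1) holds if and only if the metric is smooth**. Such a metric is smooth if it is isospectral to a smooth one (Corollary III.6).
* **The threshold is sharp.** In every dimension there is a Hölder metric with $\nu(g)=\nu_*$ and unbounded curvature for which $\Xi$ is entire (Theorem IV.2).
* Conical singularities can escape the whole spectrum. **For every $n\ge3$, the round sphere $S^n$ is isospectral to a connected singular spherical cone-manifold** (Theorem IV.3).

### I.2 Earlier work

Callias and Taubes [5] anticipated heat trace exponents that depend on a singularity. Such exponents were found by Mooers [6] and in the work collected in [3], notably [7]. For cone operators the theory was developed by Kirsten, Loya and Park [8] and by Gil, Krainer and Mendoza [9]. All these results begin with a prescribed model of the singularity.

The closest converse known to me is due to Smith and Zworski [10]; see also Smith [11]. They show that a bounded, compactly supported real potential is smooth if its relative heat trace has a complete classical expansion. There the principal part is smooth and the quadratic term has a fixed sign. For metrics the perturbation has the same order as the operator, diffeomorphisms must be factored out, and the quadratic term is definite only above $\nu_*$.

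The positivity of the leading terms of the heat coefficients goes back to Gilkey [12] and to Osgood, Phillips and Sarnak [13], who used it to estimate metrics already known to be smooth. The full second variation is in [14, 15, 16], and we rederive the case we need. Smoothing coefficients at a scale tied to the spectral parameter is a familiar device; see Ivrii [17]. Theorem III.5 is modelled on Landau's theorem for Dirichlet series with positive coefficients.

Suleymanova [18] studies whether conical singularities are audible and obtains positive answers in special cases. Inaudible singularities are known for the middle-degree Hodge spectrum [19] and for surfaces with boundary [20]. Among smooth manifolds, the round sphere is determined by its spectrum for $n\le6$ [21].

### I.3 Plan of the paper

Part II relates $\Xi$ to the resolvent and computes the quadratic term. Part III shows that this term controls the trace of a singular metric and proves the main theorem. Part IV contains the two examples.

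## II. Spectral Functions

### II.1 The trace of the resolvent

Write $\rho=\sqrt{\det g}$, $a=\rho g^{-1}$ and $A=\operatorname{diag}(\rho,a)$. We identify densities with functions using a fixed smooth measure. For $0<t\le1$ define

$$Dv=(v,\sqrt t\,dv),\quad L=D^*AD,\quad R=L^{-1}\rho=(1+t\Delta)^{-1},\quad G_k=DR^{k-1}L^{-1}D^*.$$

These operators make sense for every positive block-diagonal $A$, whether or not it comes from a metric. The energy estimate bounds each $G_k$ on $L^2$. If $A$ and $A^{-1}$ are bounded in $C^\alpha$, then, uniformly in $t$,

$$Lv=f+\sqrt t\,d^*X\ \Longrightarrow\ \|Dv\|_\infty\le C\big(\|f\|_\infty+\|X\|_\infty+t^{\alpha/2}[X]_{C^\alpha}\big),\tag{2}$$

$$\|DR^{n+1}\|_{L^2\to L^\infty}\le Ct^{-n/4}.\tag{3}$$

After dilation by $t^{-1/2}$, estimate (2) follows from the exponentially weighted energy estimate and the local Schauder estimate for equations in divergence form [22, Chapter 8]. Estimate (3) follows from (2) and Nash's bound $\|R^n\|_{L^2\to L^\infty}\le Ct^{-n/4}$.

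Fix $N=12n$. For an integer $m\ge2$ set

$$Y(t)=t^{n/2}\operatorname{Tr}R^N,\qquad \Phi(t)=(-t)^mY^{(m)}(t),\qquad \mathcal M(z)=\int_0^1t^{-z-1}\Phi(t)\,dt.$$

Since $t\partial_tR=R^2-R$, the function $\Phi$ is a fixed linear combination of the $t^{n/2}\operatorname{Tr}R^k$ with $N\le k\le N+m$. Euler's beta integral and $m$ integrations by parts give

$$\mathcal M(z)=\frac{\Gamma(m-z)\,\Gamma(N-\frac n2+z)}{\Gamma(N)}\,\Xi(z)+(\text{holomorphic for }\operatorname{Re}z>-1).\tag{4}$$

Thus $\mathcal M$ and $\Xi$ have the same singularities in the strip $-1<\operatorname{Re}z<m$.

### II.2 Perturbations of a flat metric

Let $b$ be a constant metric on $\mathbb R^n$ and $v$ a compactly supported symmetric tensor. Denote by $Q_t^b(v)$ the coefficient of $\theta^2$ in the perturbation expansion of $\Phi(t)$ for the metric $b+\theta v$. Let $\Pi_\xi$ restrict a symmetric tensor to $\xi^\perp$. Norms and traces refer to $b$.

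**Lemma II.1.** *There are Hermitian forms $\mathsf q(w)$, with $|\mathsf q(w)|\le C\min(1,w^m)$, such that*

$$Q^b_t(v)=\int\mathsf q(t|\xi|^2)\big[\Pi_\xi\hat v(\xi)\big]\,d\xi.$$

*For $0<\operatorname{Re}z<m$,*

$$\int_0^\infty w^{-z-1}\mathsf q(w)[X]\,dw=C(z)\Big(|X|^2+(2z^2-2z-1)\,|\operatorname{tr}X|^2\Big),\tag{5}$$

*where $C(z)>0$ for real $z$. This form is positive definite when $\nu_*<z<m$.*

**Proof.** Take $b$ Euclidean, and consider first $Z(t)=(4\pi t)^{n/2}\operatorname{Tr}e^{-t\Delta}$. Its first variation at $b$ is the variation of the volume, which is independent of $t$. Its second variation is a Fourier multiplier. Modulo terms independent of $t$, diffeomorphism invariance shows that this multiplier depends only on $X=\Pi_\xi\hat v$. Rotation invariance makes it a combination of $|X|^2$ and $|\operatorname{tr}X|^2$.

To find the two coefficients it suffices to use the metrics $dx^2+\sum e^{2h_i(x)}dy_i^2$, per unit transverse volume. Put $H=\sum h_i$. Fourier transformation in $y$ and conjugation by $e^{H/2}$ give the operator $-\partial_x^2+|k|^2+V$, where

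$$V=\sum k_i^2(e^{-2h_i}-1)+\tfrac12H''+\tfrac14H'^2.$$

By Duhamel's formula, the normalized one-dimensional heat trace changes, to second order, by

$$-t\int V\,dx+\frac{t^2}2\int\phi(t\xi^2)\,|\hat V|^2\frac{d\xi}{2\pi},\qquad \phi(w)=\int_0^1e^{-\tau(1-\tau)w}d\tau.$$

Average over $k$ with the Gaussian weight $e^{-t|k|^2}$. The variables $2tk_i^2$ are independent, with mean $1$ and variance $2$. With $w=t\xi^2$, the quadratic term of $Z$ therefore has the multiplier

$$(\phi(w)-1)\sum|\hat h_i|^2+\Big(\tfrac12\big(1+\tfrac w2\big)^2\phi(w)-\tfrac w4\Big)|\hat H|^2.\tag{6}$$

It is smooth at $w=0$. It is bounded, because $\phi$ has an expansion at infinity in powers of $1/w$ that begins with $2/w$.

We pass from $Z$ to $\Phi$ by averaging $Z(t\tau)$ against $e^{-\tau}\tau^{N-n/2-1}d\tau$ and applying $(-t)^m\partial_t^m$. This gives the bound on $\mathsf q$ and removes the polynomial terms of (6).

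Let $B(z)=\Gamma(z+1)^2/\Gamma(2z+2)$. On their respective strips of convergence, the Mellin transforms of $\phi$, $w\phi$ and $w^2\phi$ equal $\Gamma(-z)B(z)$ times

$$1,\qquad -2(2z+1),\qquad 4(4z^2-1).$$

This gives (5), with $C(z)$ a positive multiple of $\Gamma(m-z)\Gamma(N-\frac n2+z)B(z)$.

Finally, let $X^\circ$ be the traceless part of the $(n-1)\times(n-1)$ matrix $X$. The bracket in (5) equals

$$|X^\circ|^2+P(z)\,|\operatorname{tr}X|^2,\qquad P(z)=2z^2-2z-\frac{n-2}{n-1},\tag{7}$$

and $\nu_*$ is the larger root of $P$. $\square$

As a check, take the double of a manifold whose boundary has second fundamental form $K$. Adding the Dirichlet and Neumann coefficients of [23], its $t^{3/2}$ term is proportional to $\int\big(|K|^2+\frac12(\operatorname{tr}K)^2\big)$. This agrees with (5) at $z=3/2$.

## III. Singular Operators

### III.1 Asymptotics of the resolvent

Suppose $g\in C^\alpha\cap H^\sigma$, where we may assume $\alpha\le\frac12$. For large $\Lambda$, let $g_0$ be obtained by smoothly cutting off the frequencies above $\Lambda$ in a fixed finite atlas. Put $u=g-g_0$. Then

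$$|\partial^\gamma g_0|\le C_\gamma\Lambda^{|\gamma|-\alpha}\ \ (\gamma\ne0),\qquad \|u\|_\infty\le C\Lambda^{-\alpha},\qquad\|u\|_2\le C\Lambda^{-\sigma},\qquad\|u\|_{H^\sigma}\le C.$$

Choose a partition $\sum\chi^2=1$ subordinate to the atlas, and $\psi\in C_c^\infty(\mathbb R^n)$ with $\sum_{j\in\mathbb Z^n}\psi(x-j)^2=1$. For $\Lambda^{-1}\le r\le1$, list the functions $\chi(x)\psi(x/r-j)$ as $\psi_\mu$. Let $b_\mu$ be the value of $g_0$ at a point of $\operatorname{supp}\psi_\mu$, and define

$$S(t)=\sum_\mu Q_t^{b_\mu}(\psi_\mu u).$$

Bounded overlap and Lemma II.1 give, for $\sigma\le m$,

$$\sum_\mu\|\psi_\mu u\|_{H^\sigma}^2\le C\big(\|u\|_{H^\sigma}^2+r^{-2\sigma}\|u\|_2^2\big)\le C,\qquad |S(t)|\le Ct^\sigma\quad(t>0).\tag{8}$$

**Lemma III.1.** *Uniformly for $\sqrt t\le\Lambda^{-1}\le r\le1$,*

$$|\Phi(t)-S(t)|\le C(t\Lambda^2)^m+C\big(r^\alpha+\sqrt t/r\big)\Lambda^{-2\sigma}.$$

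**Proof.** Let $A_0$ correspond to $g_0$, and put $U=A-A_0$, so that $|U|\le C|u|$. Apply Taylor's formula to $\Phi$ along $A_0+\theta U$, $0\le\theta\le1$. By the resolvent identity and cyclicity of the trace, the $p$-th derivative is a linear combination of terms

$$t^{n/2}\operatorname{Tr}\big(V_1G_{k_1}\cdots V_pG_{k_p}\big),\qquad k_1+\dots+k_p\ge N,$$

where each $V_j$ is $U$ or its scalar block.

*Orders zero and one.* The corresponding terms of $Y$ are integrals of $1$, or of $U$, against diagonal values of kernels for the smooth metric $g_0$. The metrics $\Lambda^2g_0$ have uniformly bounded geometry. Hence the normalized diagonal values have uniform classical expansions in $t\Lambda^2$, which may be differentiated. Only integer powers occur, because $U$ is block diagonal and so the kernels carry either no derivatives or two. The operator $t^m\partial_t^m$ removes the first $m$ powers and leaves $O((t\Lambda^2)^m)$.

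*Order three.* We may assume $k_3\ge N/3\ge2n+3$. Then $G_{k_3}=EBE^*$, with $E=DR^{n+1}$ and $B$ uniformly bounded. By (3),

$$\|VE\|_{\rm HS}\le Ct^{-n/4}\|V\|_2.$$

Use this for the two factors $V_j$ adjacent to $G_{k_3}$, and the operator norm for everything else. The Taylor remainder is at most

$$C\|U\|_\infty\|U\|_2^2\le Cr^\alpha\Lambda^{-2\sigma}.$$

*Order two.* Here $\theta=0$, and we may assume $k_2\ge N/2$. Dilate the charts by $t^{-1/2}$. Every derivative of positive order of $A_0$ is then $O(t^{\alpha/2})$. The usual parametrix construction [24] shows that $G_k$ is uniformly a pseudodifferential operator of order $2-2k$, whose kernel decreases rapidly away from the diagonal. Over $\operatorname{supp}\psi_\mu$, its symbol differs from the symbol for $b_\mu$ by $O(r^\alpha)$ in every seminorm of that order.

The trace is a bilinear form in $(V_1,V_2)$ with kernel $G_{k_1}(x,y)\otimes G_{k_2}(y,x)$. The symbol of this kernel is the convolution in $\xi$ of the symbols of $G_{k_1}$ and of the transpose of $G_{k_2}$. The second symbol is integrable together with all its derivatives. The convolution therefore has bounded derivatives of all orders, and the Calderón–Vaillancourt theorem bounds the form on $L^2\times L^2$. The factor $t^{n/2}$ converts the dilated $L^2$ norms back to the original ones.

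The same theorem controls two modifications. First, multiplying the kernel by

$$\sum_\mu\psi_\mu(x)\psi_\mu(y)=1-\tfrac12\sum_\mu\big(\psi_\mu(x)-\psi_\mu(y)\big)^2$$

changes the form by $O(\sqrt t/r)$ in norm, as one sees by integrating by parts in $\xi$. Second, freezing the symbols at $b_\mu$ in each summand changes it by $O(r^\alpha)$.

On $\operatorname{supp}\psi_\mu$, the tensor $U$ equals the linearization of $g\mapsto A$ at $b_\mu$, applied to $u$, up to $O(r^\alpha|u|)$. After this replacement the $\mu$-th summand is $Q_t^{b_\mu}(\psi_\mu u)$. The quadratic part of $g\mapsto A$ makes no difference, since the first variation of $Y$ at constant coefficients is independent of $t$. $\square$

**Theorem III.2.** *For every Hölder metric, $\Xi$ is holomorphic in $\operatorname{Re}z<\nu(g)$. Moreover,*

$$\Phi(t)=O(t^\sigma)\qquad\text{whenever }0<\sigma<\min(\nu(g),m).\tag{9}$$

**Proof.** The spectrum is invariant under $C^1$ isometries, so we may assume $g\in H^{\sigma'}$ for some $\sigma'>\sigma$. Apply Lemma III.1 and (8) with $r=1$ and $\Lambda=t^{\eta-1/2}$. This gives

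$$\Phi(t)=O\big(t^{2\eta m}+t^{\sigma'(1-2\eta)}\big).$$

Taking $\eta$ small proves (9) for all large $m$. Integrating $Y^{(m)}=O(t^{\sigma-m})$ from $t=1$ then proves it for every $m>\sigma$. The first assertion follows from (4). $\square$

### III.2 Choice of coordinates

Lemma II.1 controls only $\Pi_\xi\hat u$. A coordinate condition will control the remaining components.

Let $\mathcal E^\sigma$ be the class of bounded functions that lie in $H^{\sigma'}$ for every $\sigma'<\sigma$. A bounded $f$ belongs to $\mathcal E^\sigma$ if and only if it has approximations $f_\Lambda$ with

$$|\partial^\gamma f_\Lambda|\le C_\gamma\Lambda^{|\gamma|},\qquad\|f-f_\Lambda\|_2=O(\Lambda^{-\sigma'})\quad\text{for every }\sigma'<\sigma.\tag{10}$$

Necessity follows by smoothing. For sufficiency, note that $f_{\lambda^{1-\eta}}$ contributes only $O(\lambda^{-\infty})$ at frequencies comparable to $\lambda$. In particular, $\mathcal E^\sigma$ is preserved by products and by smooth nonlinear operations.

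**Lemma III.3.** *Let $g\in C^\alpha\cap H^\sigma$. After a $C^{1,\alpha}$ diffeomorphism of $M$, the metric belongs to $C^\alpha\cap\mathcal E^\sigma$, and $\partial_ja^{ij}\in\mathcal E^\sigma$ in each chart of the atlas.*

**Proof.** Take a smooth embedding $e$ of $M$ into a Euclidean space, with tubular projection $\pi$. Put $F=(1+t\Delta)^{-1}e$, which is $C^{1,\alpha}$ by Schauder's estimate. We have

$$L(F-e)=-t\,d^*(a\,de).$$

Split $a\,de$ into its smoothing at scale $\sqrt t$ and a remainder. The divergence of the first part is $O(t^{(\alpha-1)/2})$. The remainder is $O(t^{\alpha/2})$ and is bounded in $C^\alpha$. Hence (2) gives $\|F-e\|_{C^1}=O(t^{\alpha/2})$. Fix $t$ so small that $\varphi=\pi\circ F$ is a diffeomorphism.

Let $F_0$ be defined like $F$, using $g_0$. Since $dF$ is bounded, the energy estimate gives

$$\|F-F_0\|_{H^1}\le C\|g-g_0\|_2.$$

Estimate (2), followed by interior estimates on balls of radius $1/\Lambda$, gives $|\partial^\gamma dF_0|\le C_\gamma\Lambda^{|\gamma|}$. By (10), $dF\in\mathcal E^\sigma$.

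Next we show that composition with $\varphi^{-1}$ preserves $\mathcal E^\sigma$. Smoothing $F$ at frequency $\Lambda$ and projecting gives diffeomorphisms $\varphi_\Lambda\to\varphi$ in $C^1$. They satisfy $|\partial^\gamma d\varphi_\Lambda^{\pm1}|\le C_\gamma\Lambda^{|\gamma|}$ and $\|\varphi-\varphi_\Lambda\|_2=O(\Lambda^{-1-\sigma'})$. Since

$$\|f\circ\varphi^{-1}-f_\Lambda\circ\varphi_\Lambda^{-1}\|_2\le C\|f-f_\Lambda\|_2+C\Lambda\|\varphi-\varphi_\Lambda\|_2,$$

criterion (10) applies. Therefore $\varphi_*g\in C^\alpha\cap\mathcal E^\sigma$.

Each new coordinate has the form $y^i=h(F)$ with $h$ smooth. Thus

$$\Delta y^i=t^{-1}\sum_p h_p(F)(e^p-F^p)-\sum_{p,q} h_{pq}(F)\langle dF^p,dF^q\rangle_g\in\mathcal E^\sigma.$$

In the new coordinates, $\partial_ja^{ij}=-\rho\,\Delta y^i$. $\square$

### III.3 The first anomalous singularity

**Lemma III.4.** *Let $g\in C^\alpha$, and let $\nu_0=\sup\{\sigma:g\in H^\sigma\}$ in the given atlas. Suppose that $\nu_*<\nu_0<\infty$ and that $f^i=\partial_ja^{ij}\in L^\infty\cap H^{\nu_0-1/2}$. Then $\Xi$ has no holomorphic extension to a neighbourhood of $\nu_0$.*

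**Proof.** Suppose that it has one. Fix

$$\eta=\frac{\alpha}{24\nu_0},\qquad m\ge\frac{3\nu_0}\eta.$$

Choose $\kappa\in(0,1)$ such that $\nu_0-\kappa>\nu_*$ and $\mathcal M$ is holomorphic near the closed square of centre $\nu_0$ and half-side $\kappa$. Put $\sigma=\nu_0-\epsilon$, with $\epsilon>0$ small compared with $\eta^2$ and $\kappa^2$. Below, $\delta$ denotes positive constants independent of $\lambda$.

We estimate $g$ at a large frequency $\lambda$. Take

$$T=\log\lambda,\qquad\Lambda=\lambda^{1-2\eta},\qquad r=\lambda^{-1/2},\qquad W(t)=t^{-\nu_0}\exp\Big(-\frac{\log^2(t\lambda^2)}{4T}\Big).$$

*Step 1: the spectral estimate.* By (9) and Mellin inversion,

$$I:=\int_0^1W\Phi\,\frac{dt}t=\frac{\sqrt{4\pi T}}{2\pi i}\int_{\operatorname{Re}z=-\epsilon}\mathcal M(\nu_0+z)\,\lambda^{z^2-2z}\,dz,$$

and $\mathcal M$ is bounded on this line. Replace the segment $|\operatorname{Im}z|\le\kappa$ by the other three sides of the rectangle that extends to $\operatorname{Re}z=\kappa$. On the new contour $\operatorname{Re}(z^2-2z)\le3\epsilon-\kappa^2$, with Gaussian decay at infinity. Hence $I=O(\lambda^{-\delta})$.

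*Step 2: replacement by the quadratic term.* Suppose first that $|\log(t\lambda^2)|\le2\eta T$. Then $t\Lambda^2\le\lambda^{-2\eta}$, $r^\alpha+\sqrt t/r\le2\lambda^{-\alpha/2}$, and $W\le\lambda^{2\nu_0(1+\eta)}$. Lemma III.1 gives

$$W\,|\Phi-S|\le C\big(\lambda^{-3\nu_0}+\lambda^{2\epsilon-\alpha/4}\big).$$

Outside this window, $W\le t^{-\nu_0}e^{-\eta|\log(t\lambda^2)|/2}$. By (8) and (9), the integrals of $W\Phi$ and of $WS$ there are $O(\lambda^{3\epsilon-\eta^2})$. Consequently

$$\int_0^\infty WS\,\frac{dt}t=O(\lambda^{-\delta}).\tag{11}$$

*Step 3: positivity.* Put $\ell=\log(|\xi|^2/\lambda^2)$. The left side of (11) equals

$$\sum_\mu\int|\xi|^{2\nu_0}\,J(\ell)\big[\Pi_\xi\widehat{\psi_\mu u}\big]\,d\xi,\qquad J(\ell)=\int_0^\infty\mathsf q(w)\,w^{-\nu_0}e^{-(\log w-\ell)^2/4T}\,\frac{dw}w.$$

For $|\ell|\le2\kappa T$, dominated convergence shows that $e^{\ell^2/4T}J(\ell)$ differs by $o(1)$, uniformly, from the form (5) at $z=\nu_0-\ell/2T$. These points lie in a compact subset of $(\nu_*,m)$. Hence $J(\ell)\ge c\,e^{-\ell^2/4T}$ for large $\lambda$.

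For $|\ell|\ge2\kappa T$, the inequality $e^{-x^2/4T}\le e^{T\kappa^2-\kappa|x|}$ gives $|J(\ell)|\le Ce^{-\kappa|\ell|/2}$. Thus

$$|\xi|^{2\nu_0}|J(\ell)|\le C\lambda^{4\epsilon-\kappa^2}|\xi|^{2\sigma},$$

and by (8) these frequencies contribute $O(\lambda^{-\delta})$.

On the coordinate annulus $\mathcal A=\{\lambda/2\le|\xi|\le2\lambda\}$ the variable $\ell$ is bounded. Discarding the other positive contributions, we obtain

$$\sum_\mu\int_{\mathcal A}\big|\Pi_\xi\widehat{\psi_\mu u}\big|^2d\xi\le C\lambda^{-2\nu_0-\delta}.\tag{12}$$

*Step 4: the remaining components.* Let $f_0$ be the smoothing of $f$ at frequency $\Lambda$. Then

$$\operatorname{div}\big(\psi_\mu(a-a_0)\big)=(a-a_0)\,d\psi_\mu+\psi_\mu(f-f_0)+\psi_\mu(f_0-\operatorname{div}a_0).$$

The last term is smooth at scale $1/\Lambda$, so it contributes $O(\lambda^{-\infty})$ on $\mathcal A$. The first two terms have norm $O(\lambda^{1/2}\Lambda^{-\sigma})$ in $\ell^2_\mu L^2$.

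In linear coordinates orthonormal for $b_\mu$, we have on $\operatorname{supp}\psi_\mu$

$$a-a_0=\tfrac12(\operatorname{tr}u)\,\mathrm{Id}-u+O(r^\alpha|u|).$$

Write $X_\mu=\widehat{\psi_\mu u}$ and divide the divergence estimate by $\lambda$. This gives

$$\sum_\mu\int_{\mathcal A}\Big|\big(X_\mu-\tfrac12(\operatorname{tr}X_\mu)\mathrm{Id}\big)\frac{\xi}{|\xi|}\Big|^2d\xi\le C\lambda^{-\alpha}\Lambda^{-2\sigma}\le C\lambda^{-2\nu_0-\delta}.\tag{13}$$

When $\xi$ points along the first axis, (12) controls $X_{ij}$ for $i,j>1$. Estimate (13) controls $X_{1j}$ for $j>1$, and also $X_{11}-\sum_{j>1}X_{jj}$. Together they control all of $X_\mu$.

Let $P_\lambda$ be a Littlewood–Paley multiplier supported in $\mathcal A$. Commuting it with the partition at scale $r$ costs $O((r\lambda)^{-1}\|u\|_2)$. Also $\|P_\lambda(\chi g_0)\|_2=O(\lambda^{-\infty})$. It follows that

$$\|P_\lambda(\chi g)\|_2^2\le C\lambda^{-2\nu_0-\delta}$$

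for every chart and all large $\lambda$. Hence $g\in H^{\nu_0+\delta/4}$, contrary to the definition of $\nu_0$. $\square$

We can now prove the central result.

**Theorem III.5.** *Let $g$ be a Hölder metric with $\nu_*<\nu(g)<\infty$. Then $\Xi$ is holomorphic in $\operatorname{Re}z<\nu(g)$ and has no holomorphic extension to a neighbourhood of $\nu(g)$. Thus the first violation of (1) occurs at*

$$\boxed{\,s=\tfrac n2-\nu(g).\,}$$

**Proof.** Choose a representative of class $H^\sigma$ with $\sigma>\max(\nu_*,\nu(g)-\frac12)$, and apply Lemma III.3. The resulting metric has an exponent $\nu_0\in[\sigma,\nu(g)]$. Since $\nu_0-\frac12<\sigma$, Lemma III.4 applies, and $\Xi$ is singular at $\nu_0$. Theorem III.2 forces $\nu_0=\nu(g)$. $\square$

The singularity is not asserted to be a pole of $\zeta$. For example, when $n$ is odd it can consist in the loss of a trivial zero.

**Corollary III.6.** *For a Hölder metric with $\nu(g)>\nu_*$, the following are equivalent:*

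1. *$g$ is smooth in harmonic coordinates.*
2. *$\operatorname{Tr}e^{-t\Delta}\sim\sum_{k\ge0}a_kt^{k-n/2}$ as $t\to0$, for some numbers $a_k$.*
3. *$\Xi$ is entire.*

*Within this class, $\nu(g)$ is a spectral invariant. In particular, such a metric is smooth if it is isospectral to a smooth closed manifold.*

**Proof.** The implication $1\Rightarrow2$ is classical, and $2\Rightarrow3$ follows by Mellin transformation. If $\Xi$ is entire, Theorem III.5 gives $\nu(g)=\infty$. Finally, the spectrum determines $n$ and $\Xi$, and hence $\nu(g)$. $\square$

The corollary covers, in every dimension, all $C^{1,\gamma}$ metrics with $\gamma\ge0.37$ and all Hölder metrics of class $H^2$.

## IV. Examples

### IV.1 A metric singular along a hypersurface

Let $\beta>0$. Let $f_\pm\in C_c^\infty([0,1))$ be real, with Taylor series $\sum_{j\ge1}c_j^\pm\varepsilon^j$ at $0$. On the torus with coordinates $x\in[-2,2]$, ends identified, and $y\in(\mathbb R/\mathbb Z)^{n-1}$, consider

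$$g=dx^2+e^{2h(x)}|dy|^2,\qquad h(x)=f_\pm(|x|^\beta)\quad(\pm x\ge0).\tag{14}$$

As $\xi\to+\infty$,

$$\hat h(\xi)\sim\sum_{j\ge1}\gamma_j\,\xi^{-1-j\beta},\qquad\gamma_j=\Gamma(1+j\beta)\big(c_j^+e^{-i\pi(1+j\beta)/2}+c_j^-e^{i\pi(1+j\beta)/2}\big).\tag{15}$$

In particular, $\nu(g)\ge\beta+\frac12$.

**Lemma IV.1.** *For the metric (14), $\Xi$ is meromorphic, with at most simple poles at $z_p=(1+p\beta)/2$, $p\ge2$. Its residues are*

$$C_p\,P(z_p)\sum_{j+l=p}\gamma_j\overline{\gamma_l}+E_p.\tag{16}$$

*Here $P$ is given by (7), $C_p$ is real and nonzero, $E_2=0$, and $E_p$ is a real polynomial in the $c_j^\pm$ with $j\le p-2$.*

**Proof.** On $\mathbb R^n$ consider the metrics (14) with $h$ replaced by $f_\pm(\varepsilon|x|^\beta)$, $0\le\varepsilon\le1$. Let $k_\varepsilon(t,x)$ be the density of $t^{n/2}\operatorname{Tr}R^N$. Scaling gives

$$k_1(r^2t,rx)=k_{r^\beta}(t,x).$$

The $\varepsilon$-derivatives of the coefficients grow polynomially, and the form of $L$ stays coercive under conjugation by small exponential weights. Thus $R$ depends smoothly on $\varepsilon$ as a map from $e^{-\delta\langle\cdot\rangle}L^2$ to $e^{-\delta'\langle\cdot\rangle}H^1$, for small $0<\delta'<\delta$. The inclusion of the latter space in an $L^2$ space with a slightly weaker weight belongs to the Schatten class $S_N$. Hence $\operatorname{Tr}(R^N\chi)$ is smooth in $\varepsilon$ for compactly supported $\chi$.

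Now use as weight the exponential of a small multiple of $t^{-1/2}\operatorname{dist}(\cdot,\operatorname{supp}\chi)$. It shows that changing the coefficients outside a neighbourhood of $\operatorname{supp}\chi$ alters this trace, and each of its $\varepsilon$-derivatives, by $O(t^\infty)$. Therefore $Y(t)=\int_{-2}^2k_1\,dx+O(t^\infty)$. Moreover, away from $x=0$ the localized traces have classical expansions in $t$, smoothly in $\varepsilon$.

Choose a smooth function $\psi(t,x)$ on $\{t\ge0\}$, compactly supported in $0<t+x^2<1$, with $\int_0^\infty\psi(t/r^2,x/r)\,dr/r=1$. By the preceding paragraphs,

$$K(z,\varepsilon)=\frac1{\Gamma(-z)}\iint t^{-z-1}\psi\,k_\varepsilon\,dx\,dt$$

is entire in $z$ and smooth in $\varepsilon$. Scaling gives

$$\frac1{\Gamma(-z)}\int_0^1t^{-z-1}Y\,dt=\int_0^1r^{-2z}K(z,r^\beta)\,dr+(\text{entire}).$$

Expand $K$ in $\varepsilon$. It follows that $\Xi$ has at most simple poles at the $z_p$, $p\ge0$. By the chain rule, the residue at $z_p$ is a polynomial of weight $p$ in the $c_j^\pm$, where $c_j^\pm$ has weight $j$.

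To identify its terms of degree at most two, replace $h$ by $\theta h$. Everything above is also smooth in $\theta$. The terms of order $\theta^0$ and $\theta^1$ in $Y$ are independent of $t$, up to $O(t^\infty)$, and produce no poles. By (5)–(7), the term of order $\theta^2$ in $\mathcal M$ is a nonzero constant times

$$C(z)\,P(z)\int_1^\infty\xi^{2z}|\hat h(\xi)|^2d\xi,$$

up to a function holomorphic in $0<\operatorname{Re}z<m$. Substituting (15) gives the first term of (16). A monomial of weight $p$ and degree at least three involves only indices $j\le p-2$. $\square$

Take any $\beta>\nu_*-\frac12$, with $c_1^+=1$ and $c_1^-=0$. Then $\Xi$ has a pole at $\beta+\frac12$, so every position allowed by Theorem III.5 occurs. Poles that move with the singularity, as in [3], thus appear without any choice of self-adjoint extension. At the endpoint the behaviour changes.

**Theorem IV.2.** *For every $n\ge2$ there is a Hölder metric on the $n$-torus, smooth off a hypersurface and with unbounded curvature, such that $\nu(g)=\nu_*$ and $\Xi$ is entire.*

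**Proof.** Take $\beta=\nu_*-\frac12\in(0,1)$, $c_1^+=1$ and $c_1^-=0$. The residue at $z_2=\nu_*$ vanishes because $P(\nu_*)=0$.

Let $p\ge3$, put $j=p-1$, and suppose the coefficients of index below $j$ have been chosen. Since $P(z_p)\ne0$, the coefficients $c_j^\pm$ enter (16) through a nonzero multiple of

$$c_j^+\cos\frac{\pi(j-1)\beta}2-c_j^-\cos\frac{\pi(j+1)\beta}2.$$

The two cosines cannot both vanish, since $\beta\notin\mathbb Z$. We can therefore choose $c_j^\pm$ to cancel the residue at $z_p$, without changing the earlier residues.

Borel's lemma supplies functions $f_\pm$ with the resulting Taylor series, and then $\Xi$ is entire. The sectional curvature $-(h''+h'^2)$ is unbounded as $x\to0^+$, so $\nu(g)<\infty$. Theorem III.5 gives $\nu(g)\le\nu_*$, and (15) gives the reverse inequality. $\square$

### IV.2 A cone-manifold with the spectrum of the sphere

We now leave the class of Hölder metrics. The Laplacian of a cone-manifold means the Friedrichs extension from its smooth part. The computation uses the description of spherical spectra by $1$-norms of lattice points, as in Lauret, Miatello and Rossetti [25].

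Let $\mathsf D=\{(a,b)\in\mathbb Z^2:a+b\text{ even}\}$. On $(0,\frac\pi2)\times\mathbb R^2/2\pi\mathsf D$ take the metric

$$dr^2+\sin^2r\,d\varphi_1^2+\cos^2r\,d\varphi_2^2.$$

With $\mathbb Z^2$ in place of $\mathsf D$, the completion would be the round $S^3$. With $\mathsf D$, it is the double cover of $S^3$ branched along the circles $r=0$ and $r=\frac\pi2$. Let $X$ be its quotient by the isometry $\varphi\mapsto-\varphi$.

The space $X$ is connected and has curvature $1$ off its singular set. That set consists of:

* four arcs of length $\pi/2$ and cone angle $\pi$, fixed by the involution;
* two arcs of length $\pi$ and cone angle $4\pi$, the images of the branching circles.

The solid tori $r\le\frac\pi4$ and $r\ge\frac\pi4$ become balls in the quotient, so $X$ is homeomorphic to $S^3$.

**Theorem IV.3.** *The cone-manifold $X$ is isospectral to the round $S^3$. For every $n\ge3$, its $(n-3)$-fold spherical suspension is a singular spherical cone-manifold isospectral to the round $S^n$.*

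**Proof.** The dual lattice of $\mathsf D$ is $\mathsf D^*=\mathbb Z^2\cup(\mathbb Z+\frac12)^2$. Separation of variables on the double cover gives the complete orthogonal system

$$e^{ik\cdot\varphi}\sin^{|k_1|}\!r\,\cos^{|k_2|}\!r\;P_j^{(|k_1|,|k_2|)}(\cos2r),\qquad k\in\mathsf D^*,\ j\ge0,$$

where $P_j^{(\cdot,\cdot)}$ is a Jacobi polynomial. The eigenvalues are

$$l(l+2),\qquad l=|k_1|+|k_2|+2j.$$

These functions are bounded and have finite energy, and the singular set has capacity zero. They are therefore the eigenfunctions of the Friedrichs extension. The round sphere has the same description with $k\in\mathbb Z^2$.

On $X$ there is one eigenfunction for each $j$ and each class $\{k,-k\}$. The norm $|k_1|+|k_2|$ is an integer on $\mathsf D^*$. For each integer $q\ge1$, there are $4q$ points of norm $q$ in $\mathbb Z^2$ and another $4q$ in $(\mathbb Z+\frac12)^2$. Hence $\mathsf D^*/\pm$ has $4q$ classes of norm $q$, and one class of norm zero. These are exactly the counts for $\mathbb Z^2$, so the spectra agree with multiplicities.

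By separation of variables, the spectrum of a suspension $dr^2+\sin^2r\,g$ depends only on the dimension and the spectrum of $g$. The second assertion follows by induction. $\square$

## V. Conclusions

For Hölder metrics with regularity above $\nu_*$, smoothness is necessary as well as sufficient for (1), and the first anomalous singularity measures the Sobolev regularity exactly. At the threshold the conformal part of the quadratic term vanishes, and all remaining anomalous poles can be cancelled. With conical singularities, angle excess and angle deficit can compensate each other in every eigenvalue.

## VI. Problems of interest

1. The metric of Theorem IV.2 lies in $H^\sigma$ for all $\sigma<\nu_*$. Does Corollary III.6 hold for metrics of class $H^{\nu_*}$ itself?
2. That metric satisfies (1), but it is not claimed to be isospectral to a smooth one. Can a nonsmooth Hölder metric have exactly the spectrum of a smooth metric?
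3. The space $X$ has edges of angle $4\pi$, so it is not an orbifold, and its singularities are not isolated. Can a space with only isolated conical points, as in [18], be isospectral to a round sphere?
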